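\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{{\bf Q}}
\newcommand{\RR}{{\bf R}}
\newcommand{\CC}{{\bf C}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hdg}{\operatorname{Hdg}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Hodge loci of K\"ahler families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Cattani, Deligne and Kaplan on the algebraicity of Hodge loci from projective families to K\"ahler families, and we show that it fails if only the fibres are assumed to be K\"ahler. The main point is that the largest rationally polarizable sub-Hodge structure cannot jump in a K\"ahler family over an algebraic base. We also prove that if one fibre of a fibration of a compact K\"ahler manifold is Moishezon, then all smooth fibres are projective.
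\end{abstract}

\maketitle

\section{Introduction}

The Hodge locus of a rational cohomology class in a family of compact K\"ahler manifolds is the set of parameters at which some flat translate of the class has type $(p,p)$. For a projective family over an algebraic base, the Hodge conjecture predicts that this set is algebraic, and Cattani, Deligne and Kaplan proved this unconditionally in \cite{CDK}. A second proof was given by Bakker, Klingler and Tsimerman \cite{BKT}, and the distribution of these loci is studied in \cite{BKU}. These papers work with a polarization defined over $\QQ$.

\medskip
For K\"ahler manifolds the Hodge conjecture is false, even when subvarieties are replaced by coherent sheaves (Zucker \cite{Z}, Voisin \cite{V}). Moreover, a K\"ahler class only gives a polarization over $\RR$. The rational Hodge structures need not be semisimple, and their Mumford--Tate groups need not be reductive. This raises the question whether Hodge loci are still algebraic, which to our knowledge has not been settled. The answer depends on the following distinction.

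\begin{defn}
A {\it family of K\"ahler manifolds} is a proper holomorphic submersion $f:X\to S$ onto a connected manifold whose fibres $X_s$ are connected and K\"ahler. It is a {\it K\"ahler family} if some $\omega\in H^0(S,R^2f_*\RR)$ is a K\"ahler class on every fibre.
\end{defn}

The second condition holds whenever $X$ is K\"ahler. Our first two results answer the question.

\begin{theo}\label{algebraic}
Let $f:X\to S$ be a K\"ahler family over a smooth quasi-projective variety. Then the Hodge locus of any class $v\in H^{2p}(X_s,\QQ)$ is a closed algebraic subset of $S$.
\end{theo}

\begin{theo}\label{dense}
There is a family of two-dimensional complex tori over an abelian surface $S$ in which the Hodge locus of some class of degree $2$ is a dense leaf of a linear foliation. The projective fibres are parametrized by a countable union of such leaves.
\end{theo}

Theorem \ref{algebraic} is proved in Section \ref{s:loci}, together with the finiteness statement of \cite{CDK}, for all integral variations of Hodge structure with a real polarization. We do not redo the asymptotic analysis of \cite{CDK}. Instead we reduce to their theorem by a structural result. For a rational Hodge structure $H$, let $P(H)$ be the largest sub-Hodge structure that is polarizable over $\QQ$. It contains all Hodge classes. Call a connected manifold {\it quasi-K\"ahler} if it is Zariski open in a compact K\"ahler manifold.

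\begin{theo}\label{nojump}
Let $V$ be an $\RR$-polarizable variation of rational Hodge structure on a quasi-K\"ahler manifold $S$. There is a $\QQ$-polarizable subvariation $P(V)\subset V$ such that $P(V)_s=P(V_s)$ for every $s\in S$.
\end{theo}

The point is that the equality holds at all points, including the special ones. It follows that a single rationally polarized variation controls the Hodge classes in all the tensor powers $V^{a,b}=V^{\otimes a}\otimes (V^\vee)^{\otimes b}$. We write $\MT$ for the Mumford--Tate group.

\begin{theo}\label{MT}
Let $V$ and $S$ be as in Theorem \ref{nojump}. There is a finite direct sum $V'$ of $\QQ$-polarizable subvariations of the $V^{a,b}$ such that, for every $s\in S$,
$$
\MT(V_s)=\{g\in \GL(V_s):\ gV'_s=V'_s \ \text{ and }\ g|_{V'_s}\in \MT(V'_s)\}.
$$
\end{theo}

Thus $V$ and $V'$ have the same special subvarieties (Corollary \ref{special}), and questions about their distribution reduce to the rationally polarized case.

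\medskip
The last result concerns the set of projective fibres. Locally, this set is often a dense countable union of proper analytic subsets; see \cite{FP}, \cite{K}. A compact K\"ahler total space leaves no room for this behaviour.

\begin{theo}\label{projective}
{\rm (i)} If one fibre of a K\"ahler family over a quasi-K\"ahler manifold is projective, then all fibres are projective.

\smallskip
{\rm (ii)} Let $f:X\to Y$ be a surjective holomorphic map with connected fibres from a connected compact K\"ahler manifold to a normal complex space. Let $S$ be the set of smooth points of $Y$ over which $f$ is a submersion. If, for some $y\in Y$, all irreducible components of $f^{-1}(y)$ are Moishezon, then $X_s$ is projective for every $s\in S$.
\end{theo}

The closest earlier criteria assume that the holomorphic $2$-forms of $X$ vanish on a smooth fibre (Voisin, in \cite[Proposition 2.1]{Ca}, and Chen \cite{Ch}), or that they come from the base, or that there is a relatively big line bundle (Claudon and H\"oring \cite{CH}). Koll\'ar \cite{K} propagates projectivity from one fibre when $f$ is bimeromorphic to a projective morphism. In a different direction, real polarizations of variations of weight one are used in \cite{CHL} to deform torus fibrations to projective ones. Here the family stays fixed.

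\subsubsection*{Organization of the paper}
Section \ref{s:pol} compares real and rational polarizations. In Section \ref{s:mon} we polarize the algebra generated by the monodromy by a rational trace form, and deduce Theorem \ref{nojump}. Theorems \ref{algebraic} and \ref{MT} follow in Section \ref{s:loci}. Section \ref{s:proj} contains the proof of Theorem \ref{projective}, and Section \ref{s:ex} the construction for Theorem \ref{dense}.

\section{Real and rational polarizations}\label{s:pol}

\subsection{Hodge structures}

Hodge structures are rational and pure, and we allow morphisms to shift the bidegree by some $(r,r)$. Let $H$ have weight $k$. Let $h(z)$ act on $H^{p,q}$ by $z^p\bar z^q$, and set $C=h(i)$. We denote by $\Hdg(H)$ the space of rational classes of type $(k/2,k/2)$.

\begin{defn}
Let $K=\QQ$ or $\RR$. A {\it $K$-polarization} of $H$ is a $(-1)^k$-symmetric bilinear form $\psi:H_K\times H_K\to K$ which is invariant under $h(z)$ for $|z|=1$, and such that $\psi(x,Cy)$ is positive definite on $H_\RR$.
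\end{defn}

The first two conditions already imply that $\psi(x,Cy)$ is symmetric. The $\QQ$-polarizable Hodge structures are semisimple, and they are stable under direct sums, tensor products, duals, subobjects and quotients. A sum of $\QQ$-polarizable sub-Hodge structures of any $H$ is therefore $\QQ$-polarizable. Hence there is a largest one, $P(H)$, and it contains $\Hdg(H)$.

\subsection{Projection to the Hodge classes}

If $H$ is $\QQ$-polarizable, then $\Hdg(H)$ has a unique complementary sub-Hodge structure. This gives a projection
$$
\pi:\ H_\RR\longrightarrow \Hdg(H)\otimes_\QQ\RR,
$$
which commutes with all morphisms between $\QQ$-polarizable Hodge structures. Boucksom observed that on a projective manifold $\pi$ takes K\"ahler classes to K\"ahler classes \cite[Theorem 1.2.13]{B}. We need the following analogue.

\begin{lemma}\label{projection}
Let $H$ be $\QQ$-polarizable, and let $\psi\in (H^\vee\otimes H^\vee)_\RR$ be an $\RR$-polarization. Then $\pi(\psi)$ is an $\RR$-polarization.
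\end{lemma}

\noindent{\bf Proof.}
The form $\pi(\psi)$ is invariant under $h(z)$ for $|z|=1$. It is $(-1)^k$-symmetric because $\pi$ commutes with the exchange of the two factors. It remains to prove positivity.

Choose a $\QQ$-polarization $\psi_0$ and set $\langle x,y\rangle=\psi_0(x,Cy)$. The map $a\mapsto\psi_0(a\,\cdot,\cdot)$ is an isomorphism of Hodge structures $\End(H)\to H^\vee\otimes H^\vee$. If $\psi$ corresponds to $a$, then $\pi(\psi)$ corresponds to $b=\pi(a)$, and
$$
\psi(x,Cy)=\langle ax,y\rangle,\qquad \pi(\psi)(x,Cy)=\langle bx,y\rangle .
$$
So $a$ and $b$ are self-adjoint for $\langle\,,\rangle$, and $a$ is positive definite.

Let $E=\Hdg(\End(H))$. For $e\in E$, the map $x\mapsto \Tr(xe)$ is a morphism $\End(H)\to\QQ$. It follows that $\Tr(be)=\Tr(ae)$ for all $e\in E_\RR$. Let $\lambda$ be an eigenvalue of $b$, and let $e$ be the orthogonal projector onto its eigenspace. As $e$ is a real polynomial in $b$, it lies in $E_\RR$. Therefore
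$$
\lambda\Tr(e)=\Tr(be)=\Tr(ae)=\Tr(eae)>0,
$$
and $\lambda>0$.
\qed

\subsection{Variations}

A {\it variation} on $S$ is a variation of rational Hodge structure, with no polarization assumed. It is {\it $K$-polarizable} if there is a flat form which is a $K$-polarization of every fibre. For a K\"ahler family, the Lefschetz decomposition with respect to $\omega$ is flat. The Hodge--Riemann relations then show that $R^kf_*\QQ$ is $\RR$-polarizable.

\medskip
We use the theorem of the fixed part and the semisimplicity theorem, due to Griffiths, Deligne and Schmid \cite[\S 7]{S}. They hold for polarized complex variations, so the polarization need not be rational; see \cite[1.11--1.13]{D3}.

\begin{theo}\label{fixed}
Let $V$ be an $\RR$-polarizable variation on a quasi-K\"ahler manifold $S$.

\smallskip
{\rm (i)} The Hodge components of a global flat section of $V_\CC$ are flat. Thus $H^0(S,V)$ is a sub-Hodge structure of $V_s$, and its Hodge structure does not depend on $s$.

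\smallskip
{\rm (ii)} The local system $V$ is semisimple.
\end{theo}

\begin{prop}\label{onefibre}
Let $V$ be as in Theorem \ref{fixed}. If one fibre $V_s$ is $\QQ$-polarizable, then $V$ is $\QQ$-polarizable.
\end{prop}

\noindent{\bf Proof.}
Let $k$ be the weight, and let $F$ be the space of flat rational $(-1)^k$-symmetric forms on $V$. By Theorem \ref{fixed} (i), it is a sub-Hodge structure of $V_s^\vee\otimes V_s^\vee$, hence it is $\QQ$-polarizable. Let $\psi\in F_\RR$ be a polarization of $V$. Then $\pi(\psi)$ lies in $\Hdg(F)\otimes\RR$, and it polarizes $V_s$ by Lemma \ref{projection}. So does any $\psi_0\in\Hdg(F)$ close enough to $\pi(\psi)$.

By Theorem \ref{fixed} (i), $\psi_0$ is a Hodge class at every $t\in S$. The forms $\psi_0(x,C_ty)$ are thus symmetric and non-degenerate, and they depend continuously on $t$. They are positive definite at $s$, hence everywhere.
\qed

\section{The monodromy algebra}\label{s:mon}

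Let $V$ be a variation with an $\RR$-polarization $\psi$ on a quasi-K\"ahler manifold $S$. Fix $s\in S$. Let $\Gamma\subset\GL(V_s)$ be the monodromy group, and let $A\subset\End(V_s)$ be its $\QQ$-linear span. The adjoint involution of $\End(V_s)_\RR$ is defined by
$$
\psi(ax,y)=\psi(x,a^\dagger y).
$$
In general it is not defined over $\QQ$. However, its restriction to $A$ is.

\begin{prop}\label{algebra}
The algebra $A$ is a sub-Hodge structure of $\End(V_s)$, and the trace form $(a,b)\mapsto\Tr(ab^\dagger)$ is a $\QQ$-polarization of $A$.
\end{prop}

\noindent{\bf Proof.}
As in \cite[\S 4.2]{D1}, consider the commutant $B=H^0(S,\End(V))$ of $A$. By Theorem \ref{fixed} (i), $B_\RR$ is stable under conjugation by all $h(z)$. By Theorem \ref{fixed} (ii) and the double centralizer theorem, $A$ is the commutant of $B$. So $A_\RR$ is also stable under these conjugations, and $A$ is a sub-Hodge structure of weight $0$.

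For $\gamma\in\Gamma$ we have $\gamma^\dagger=\gamma^{-1}$. Hence $A^\dagger=A$, and the trace form takes rational values on $A$. It is symmetric, and it is invariant under conjugation by the isometries $h(z)$, $|z|=1$.

The Weil operator of $A$ is conjugation by $C$. Since $C^\dagger=C^{-1}=\pm C$, the adjoint of $a$ for the scalar product $\psi(x,Cy)$ is $a^*=C^{-1}a^\dagger C=(CaC^{-1})^\dagger$. Thus
$$
\Tr\bigl(a\,(CaC^{-1})^\dagger\bigr)=\Tr(aa^*)>0
$$
for all non-zero $a\in A_\RR$.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{nojump}.}
Evaluation $A\otimes P(V_s)\to V_s$ is a morphism of Hodge structures. Its source is $\QQ$-polarizable by Proposition \ref{algebra}, so its image lies in $P(V_s)$. Hence $P(V_s)$ is stable under $\Gamma$, and it is the fibre at $s$ of a local subsystem $U\subset V$.

The $\psi$-orthogonal projector of $V_{s,\RR}$ onto $P(V_s)_\RR$ has type $(0,0)$ and commutes with $\Gamma$. It extends to a flat endomorphism of $V_\RR$ with image $U_\RR$, and this endomorphism has type $(0,0)$ everywhere by Theorem \ref{fixed} (i). So $U_\RR$ is a direct summand of the real variation $V_\RR$, and $U$ is a subvariation of $V$. By Proposition \ref{onefibre}, $U$ is $\QQ$-polarizable.

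It follows that $U_t\subset P(V_t)$ for all $t\in S$, and so $\dim P(V_s)\leqslant\dim P(V_t)$. The point $s$ was arbitrary, hence these dimensions are equal, and $U_t=P(V_t)$. Set $P(V)=U$.
\qed

\medskip
In particular, the failure of rational polarizability comes from a constant Hodge structure.

\begin{coro}
The variation $V$ is a quotient of $U\otimes H$, where $U$ is a $\QQ$-polarizable variation and $H$ is a constant Hodge structure.
\end{coro}

\noindent{\bf Proof.}
Take $H=V_s$ and $U=P(H^\vee\otimes V)$. Then $U_s$ contains the identity of $V_s$, which is a Hodge class. So the evaluation map $U\otimes H\to V$ is surjective at $s$, hence everywhere.
\qed

\begin{coro}
In a K\"ahler family over a quasi-K\"ahler manifold, the algebraic dimension of the Albanese torus of $X_s$ does not depend on $s$.
\end{coro}

\noindent{\bf Proof.}
The algebraic dimension of a torus is the dimension of its largest abelian quotient. For the Albanese torus, this is $\frac12\dim P(H^1(X_s,\QQ))$.
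\qed

\begin{example}
The hypothesis on $S$ cannot be dropped. On $\RR^4/\ZZ^4$, let $\omega=dx_1\wedge dy_1+\sqrt2\,dx_2\wedge dy_2$. The linear complex structures compatible with $\omega$ give a K\"ahler family over the Siegel half-space. Some fibres are products of elliptic curves. A class which has type $(1,1)$ on all fibres is invariant under the symplectic group, hence proportional to $\omega$. So the very general fibre has Picard number $0$, and $P(H^1)$ jumps.
\end{example}

\section{Hodge loci and Mumford--Tate groups}\label{s:loci}

\subsection{Algebraicity}

Let $V$ be a variation of even weight with a flat lattice $V_\ZZ$ and an $\RR$-polarization $\psi$. For $c>0$, set
$$
Z(V,\psi,c)=\{(t,u):\ t\in S,\ \ u\in V_{\ZZ,t}\cap\Hdg(V_t),\ \ \psi(u,u)\leqslant c\}.
$$
This is an analytic subspace of the \'etale space of $V_\ZZ$. If $S$ is a smooth algebraic variety and $\psi$ is integral, then \cite[Theorem 1.1]{CDK} states that $Z(V,\psi,c)$ is an algebraic variety, finite over $S$.

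\begin{theo}\label{finite}
If $S$ is smooth and quasi-projective, then $Z(V,\psi,c)$ is an algebraic variety, finite over $S$, for every $\RR$-polarization $\psi$.
\end{theo}

\noindent{\bf Proof.}
Let $U=P(V)$, with the lattice $U\cap V_\ZZ$, and choose an integral polarization $\psi_0$ of $U$. By Theorem \ref{nojump}, all Hodge classes of all fibres of $V$ lie in $U$. Since $U_\RR$ is a direct summand of $V_\RR$, the loci of Hodge classes of $U$ and $V$ agree as analytic spaces.

Write $\psi|_U=\psi_0(a\,\cdot,\cdot)$, where $a$ is a flat endomorphism of $U_\RR$. At each $t$, it is self-adjoint and positive definite for $\psi_0(x,C_ty)$. As $a$ is flat, its least eigenvalue $\lambda>0$ does not depend on $t$. A Hodge class $u$ satisfies $C_tu=u$, so $\psi(u,u)\geqslant\lambda\psi_0(u,u)$. Therefore
$$
Z(V,\psi,c)\subset Z(U,\psi_0,c/\lambda).
$$
The right hand side is algebraic and finite over $S$. The function $\psi(u,u)$ is locally constant on it, so the left hand side is a union of connected components.
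\qed

\medskip
\noindent{\bf Proof of Theorem \ref{algebraic}.}
Let $V=R^{2p}f_*\QQ$, with the lattice given by integral cohomology. We may assume that $v$ is integral. Choose $c>0$ with $c\geqslant\psi(v,v)$. The pairs $(t,u)\in Z(V,\psi,c)$ such that $u$ is a flat translate of $v$ form a union of connected components. Its image in $S$ is the Hodge locus of $v$, which is thus closed and algebraic by Theorem \ref{finite}.
\qed

\subsection{Special subvarieties}

If $H$ is a direct sum of Hodge structures, then $\MT(H)$ is the smallest algebraic $\QQ$-subgroup of $\GL(H)$ whose real points contain all $h(z)$. As this group need not be reductive, we describe it by the lines that it preserves.

\medskip
\noindent{\bf Proof of Theorem \ref{MT}.}
Let $T$ run through the finite direct sums of the $V^{a,b}$, and define $P(T)$ summand by summand. Let $K_s(T)\subset\GL(V_s)$ be the algebraic subgroup which fixes $P(T)_s$ pointwise. We have $K_s(T\oplus T')=K_s(T)\cap K_s(T')$. By noetherianity, there is a $T_0$ such that
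\begin{equation}\label{minimal}
K_s(T_0)\subset K_s(T)\qquad\text{for all }T
\end{equation}
at one point $s$. The $P(T)$ are local systems, so parallel transport gives \eqref{minimal} at every point. Set $V'=P(T_0)$.

Fix $s\in S$. Let $G\subset\GL(V_s)$ be the stabilizer of the subspace $V'_s$, and let $\rho:G\to\GL(V'_s)$ be the restriction map. Since $V'_s$ is stable under all $h(z)$, we have $\MT(V_s)\subset G$ and $\rho(\MT(V_s))=\MT(V'_s)$. It remains to show that $\ker\rho=K_s(T_0)$ is contained in $\MT(V_s)$.

By Chevalley's theorem \cite[Proposition 3.1]{D2}, $\MT(V_s)$ is the stabilizer of a rational line $\ell$ in some $T_s$. This line is stable under all $h(z)$, so it is spanned by a Hodge class. Theorem \ref{nojump} gives $\ell\subset P(T)_s$. By \eqref{minimal}, $K_s(T_0)$ fixes $\ell$, and hence it lies in $\MT(V_s)$.
\qed

\begin{coro}\label{special}
Identify the fibres at $s,t\in S$ by parallel transport along a path. Then $\MT(V_t)\subset\MT(V_s)$ if and only if $\MT(V'_t)\subset\MT(V'_s)$. Thus the loci on which the Mumford--Tate group drops are the same for $V$ and for $V'$.
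\end{coro}

\noindent{\bf Proof.}
Parallel transport preserves $G$ and $\rho$. At each point, the group $\MT(V')$ is the image of $\MT(V)$ under $\rho$, and $\MT(V)$ is the preimage of $\MT(V')$.
\qed

\section{Projective fibres}\label{s:proj}

\subsection{Nef classes}

If $M$ is a projective manifold, then $H^2(M,\QQ)$ is $\QQ$-polarizable, and $\pi$ is a projection onto the real N\'eron--Severi space. The second assertion below is the result of Boucksom mentioned earlier.

\begin{lemma}\label{nef}
Let $M$ be a projective manifold of dimension $d\geqslant 1$. Let $\beta\in H^{1,1}(M,\RR)$ be nef with $\beta^d>0$, and set $\alpha=\pi(\beta)$. Then $\alpha^k\beta^{d-k}>0$ for $0\leqslant k\leqslant d$. If $\beta$ is K\"ahler, then so is $\alpha$.
\end{lemma}

\noindent{\bf Proof.}
Cup product with a Hodge class is a morphism of Hodge structures. Hence
\begin{equation}\label{pairing}
\alpha\cdot\gamma=\beta\cdot\gamma\qquad\text{for all }\gamma\in\Hdg(H^{2d-2}(M,\QQ))\otimes\RR .
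\end{equation}
In particular $\alpha$ is non-negative on curves, so it is nef by Kleiman's theorem. Let $\theta$ be an ample class. If $\beta$ is K\"ahler, the same argument applied to $\beta-\epsilon\theta$ shows that $\alpha-\epsilon\theta$ is nef for small $\epsilon>0$. So $\alpha$ is K\"ahler.

In general, $\beta-\epsilon\theta$ is pseudo-effective for some $\epsilon>0$ by \cite[Theorem 0.5]{DP}. Its product with $d-1$ nef classes is therefore non-negative. This gives $\alpha^k\beta^{d-k}\geqslant\epsilon^{d-k}\alpha^k\theta^{d-k}$. Together with \eqref{pairing}, it also gives
$$
\alpha^j\theta^{d-j}=\beta\,\alpha^{j-1}\theta^{d-j}\geqslant\epsilon\,\alpha^{j-1}\theta^{d-j+1}\qquad(1\leqslant j\leqslant d).
$$
Thus $\alpha^k\beta^{d-k}\geqslant\epsilon^d\theta^d>0$.
\qed

\subsection{Smooth fibres}

\begin{prop}\label{smooth}
Let $f:X\to S$ be a K\"ahler family with class $\omega$. Suppose that $\omega\in I_\RR$, where $I\subset H^0(S,R^2f_*\QQ)$ is a subspace with a Hodge structure such that $I\to H^2(X_t,\QQ)$ is a morphism for every $t$. If one fibre is projective, then all fibres are projective.
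\end{prop}

\noindent{\bf Proof.}
Let $B\subset S$ be a coordinate ball containing a point $s$ such that $X_s$ is projective. As $S$ is connected, it suffices to show that all fibres over $B$ are projective.

The Hodge structure $I$ embeds in $H^2(X_s,\QQ)$, so it is $\QQ$-polarizable. By Lemma \ref{nef}, the class $\pi(\omega)\in\Hdg(I)\otimes\RR$ is K\"ahler on $X_s$. Hence some $\eta\in\Hdg(I)$ is K\"ahler on $X_s$. Note that $\eta$ has type $(1,1)$ on every fibre.

A positive multiple of $\eta$ comes from $H^2(f^{-1}(B),\ZZ)$. The sheaf $R^2f_*\mathcal O_X$ is locally free and commutes with base change, because the Hodge numbers are constant. So the image of this class in
$$
H^2(f^{-1}(B),\mathcal O)=H^0(B,R^2f_*\mathcal O_X)
$$
is zero. It is therefore the Chern class of a line bundle $L$ on $f^{-1}(B)$, and $L$ is ample on $X_s$.

For each large $m$, the higher cohomology of $L^m$ vanishes on $X_s$, hence on the nearby fibres. The set of $t\in B$ with $h^0(X_t,L^m)\geqslant\chi(X_s,L^m)$ thus contains a neighbourhood of $s$. It is a closed analytic subset by semicontinuity, so it equals $B$. Consequently $L$ is big on every $X_t$, $t\in B$. These fibres are Moishezon and K\"ahler, hence projective by Moishezon's theorem.
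\qed

\subsection{Singular fibres}

We use the following theorem of Collins and Tosatti \cite[Theorem 1.1]{CT}. It is applied to the fibres of a K\"ahler fibration in \cite{Ch} as well.

\begin{theo}\label{CT}
Let $Z$ be a compact analytic subset of a K\"ahler manifold $(X,\omega)$, and let $\alpha$ be a closed real $(1,1)$-form on $X$. Suppose that $\int_W\alpha^k\wedge\omega^{\dim W-k}>0$ for all irreducible analytic subsets $W\subset Z$ and all $1\leqslant k\leqslant\dim W$. Then $\alpha+i\partial\bar\partial\varphi$ is a K\"ahler form near $Z$ for some smooth function $\varphi$.
\end{theo}

\noindent{\bf Proof of Theorem \ref{projective}.}
Part (i) is Proposition \ref{smooth} with $I=H^0(S,R^2f_*\QQ)$, which satisfies the hypothesis by Theorem \ref{fixed} (i).

\medskip
In part (ii), Proposition \ref{smooth} applies to the image of $H^2(X,\QQ)$ in $H^0(S,R^2f_*\QQ)$. So it suffices to find one projective fibre over $S$. Let $n$ be the dimension of these fibres; we may assume that $n\geqslant2$. Let $\omega$ be a K\"ahler class on $X$, and set $Z=f^{-1}(y)$.

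Let $\tilde Z$ be a disjoint union of projective resolutions of the components of $Z$. Set
$$
N=\ker\bigl(H^2(X,\QQ)\to H^2(\tilde Z,\QQ)\bigr),\qquad J=H^2(X,\QQ)/N .
$$
Then $J$ is $\QQ$-polarizable. For every irreducible analytic subset $W\subset Z$, there is a projective manifold $\tilde W$ and a generically finite surjection $\mu:\tilde W\to W$ which factors through $\tilde Z$. To obtain it, take a component of the preimage of $W$ that dominates $W$, cut it by general hyperplanes, and resolve the singularities.

We claim that $N$ restricts to zero on $X_s$ for $s\in S$. Choose points $s_j\in S$ tending to $y$. The cycles $X_{s_j}$ are homologous to $X_s$, so their volume is constant. By the compactness theorem for cycles of bounded volume \cite{L}, a subsequence converges to an effective $n$-cycle. This cycle is supported in $Z$ and is homologous to $X_s$. Let $\kappa\in N_\CC$ have pure Hodge type. Its pull-back to every $\tilde W$ is zero, and hence
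$$
\int_{X_s}\kappa\,\omega^{n-1}=0,\qquad \int_{X_s}\kappa\,\bar\kappa\,\omega^{n-2}=0 .
$$
The first equality says that $\kappa|_{X_s}$ is primitive. By the Hodge--Riemann relations, the second then gives $\kappa|_{X_s}=0$. This proves the claim, so restriction defines a morphism $J\to H^2(X_s,\QQ)$.

Let $\omega_J\in J_\RR$ be the image of $\omega$, and lift $\pi(\omega_J)$ to a class $\alpha\in H^{1,1}(X,\RR)$. For $\mu:\tilde W\to W$ as above, $J\to H^2(\tilde W,\QQ)$ is a morphism of $\QQ$-polarizable Hodge structures. So $\mu^*\alpha=\pi(\mu^*\omega)$. The class $\mu^*\omega$ is nef with positive top self-intersection, and Lemma \ref{nef} shows that $\alpha$ satisfies the hypothesis of Theorem \ref{CT}.

Thus $\alpha$ is K\"ahler near $Z$, and hence on $X_s$ for $s\in S$ close to $y$. By the claim, $\alpha|_{X_s}$ is the image of $\pi(\omega_J)$, so it is a real combination of Hodge classes. Therefore $X_s$ has a rational K\"ahler class, and it is projective by Kodaira's theorem.
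\qed

\section{A family of tori with dense Hodge loci}\label{s:ex}

In \cite{K}, Koll\'ar mentions a dense line in a two-dimensional torus to explain why his description of the set of projective fibres is only local. We construct a family in which such lines occur.

\medskip
\noindent{\bf Proof of Theorem \ref{dense}.}
Let $\zeta=e^{2\pi i/5}$, and let $\sigma$ be the automorphism of $\QQ(\zeta)$ with $\sigma(\zeta)=\zeta^2$. Let $a\in\ZZ[\zeta]$ act on $\CC^2$ by $(z,w)\mapsto(z+a,w+\sigma(a))$. Since $\{\mathrm{id},\sigma\}$ is a CM type, the quotient $S$ is an abelian surface.

For $z\in\CC$, let $L_z\subset\CC^2$ be the lattice with basis
$$
e_1=(1,0),\qquad e_2=(\zeta,0),\qquad e_3=(0,1),\qquad e_4=(z,\zeta^2),
$$
and set $T_z=\CC^2/L_z$. These tori form a holomorphic family over the $(z,w)$-plane. Every $a\in\ZZ[\zeta]$ can be written uniquely as $a=p+q\zeta^2$ with $p,q\in\ZZ+\ZZ\zeta$. Set $g_a(x,y)=(x+qy,y)$. Then $g_{a+b}=g_ag_b$, the map $g_a$ fixes $e_1$ and $e_2$, and
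$$
g_a(0,1)=(0,1)+(q,0),\qquad g_a(z,\zeta^2)=(z+a,\zeta^2)-(p,0).
$$
Hence $g_a(L_z)=L_{z+a}$. So the action of $\ZZ[\zeta]$ lifts to the family, which descends to a family of tori over $S$.

By Poincar\'e duality, we identify $H^2(T_z,\ZZ)$ with $\bigwedge^2L_z$. A class $c=\sum_{i<j}c_{ij}\,e_i\wedge e_j$ with rational coefficients has type $(1,1)$ if and only if $\int_c dx\wedge dy=0$, that is,
\begin{equation}\label{period}
c_{13}+c_{23}\zeta+c_{14}\zeta^2+c_{24}\zeta^3=c_{34}\,z .
\end{equation}
For $c=e_3\wedge e_4$ this equation is $z=0$. The Hodge locus of $c$ in $S$ is therefore the image of $\{0\}\times\CC$, a leaf of the foliation $dz=0$. The preimage in $\CC^2$ of the leaf through $(z_0,0)$ is $(z_0+\ZZ[\zeta])\times\CC$. As $\ZZ[\zeta]$ is dense in $\CC$, every leaf is dense in $S$.

If $z\notin\QQ(\zeta)$, then \eqref{period} shows that all Hodge classes are multiples of $e_1\wedge e_2$. This class has square zero, so $T_z$ is not projective. If $z\in\QQ(\zeta)$, there is a Hodge class $c$ with $c_{34}\neq0$. Then $c+m\,e_1\wedge e_2$ has positive square for a suitable integer $m$, so the surface $T_z$ is projective. The projective fibres are thus parametrized by the image of $\QQ(\zeta)\times\CC$.
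\qed

\begin{remark}
This family has a zero section, so the Kummer construction applies to it fibrewise. We obtain a family of K3 surfaces over $S$ with the same set of projective fibres. By Theorem \ref{projective} (i), neither family is a K\"ahler family.
\end{remark}

\begin{thebibliography}{BKU}

\bibitem[BKT]{BKT} B. Bakker, B. Klingler, J. Tsimerman, {\it Tame topology of arithmetic quotients and algebraicity of Hodge loci}, J. Amer. Math. Soc. {\bf 33} (2020), 917--939.

\bibitem[BKU]{BKU} G. Baldi, B. Klingler, E. Ullmo, {\it On the distribution of the Hodge locus}, Invent. Math. {\bf 235} (2024), 441--487.

\bibitem[B]{B} S. Boucksom, {\it C\^ones positifs des vari\'et\'es complexes compactes}, Thesis, Grenoble, 2002.

\bibitem[Ca]{Ca} F. Campana, {\it Isotrivialit\'e de certaines familles k\"ahl\'eriennes de vari\'et\'es non projectives}, Math. Z. {\bf 252} (2006), 147--156.

\bibitem[CDK]{CDK} E. Cattani, P. Deligne, A. Kaplan, {\it On the locus of Hodge classes}, J. Amer. Math. Soc. {\bf 8} (1995), 483--506.

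\bibitem[Ch]{Ch} J. Chen, {\it Criteria for a fiberwise Fujiki/K\"ahler family to be locally Moishezon/projective}, arXiv:2503.07548.

\bibitem[CH]{CH} B. Claudon, A. H\"oring, {\it Projectivity criteria for K\"ahler morphisms}, arXiv:2404.13927.

\bibitem[CHL]{CHL} B. Claudon, A. H\"oring, H.-Y. Lin, {\it The fundamental group of compact K\"ahler threefolds}, Geom. Topol. {\bf 23} (2019), 3233--3271.

\bibitem[CT]{CT} T. Collins, V. Tosatti, {\it A singular Demailly--P\u aun theorem}, C. R. Math. Acad. Sci. Paris {\bf 354} (2016), 91--95.

\bibitem[D1]{D1} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math. IH\'ES {\bf 40} (1971), 5--57.

\bibitem[D2]{D2} P. Deligne, {\it Hodge cycles on abelian varieties}, in: Lecture Notes in Math. {\bf 900}, Springer, 1982, 9--100.

\bibitem[D3]{D3} P. Deligne, {\it Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. {\bf 67}, Birkh\"auser, 1987, 1--19.

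\bibitem[DP]{DP} J.-P. Demailly, M. P\u aun, {\it Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. {\bf 159} (2004), 1247--1274.

\bibitem[FP]{FP} A. Fujiki, M. Pontecorvo, {\it Non-upper-semicontinuity of algebraic dimension for families of compact complex manifolds}, arXiv:0903.4232.

\bibitem[K]{K} J. Koll\'ar, {\it Seshadri's criterion and openness of projectivity}, arXiv:2105.06242.

\bibitem[L]{L} D. Lieberman, {\it Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds}, in: Lecture Notes in Math. {\bf 670}, Springer, 1978, 140--186.

\bibitem[S]{S} W. Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. {\bf 22} (1973), 211--319.

\bibitem[V]{V} C. Voisin, {\it A counterexample to the Hodge conjecture extended to K\"ahler varieties}, Int. Math. Res. Not. 2002, no. 20, 1057--1075.

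\bibitem[Z]{Z} S. Zucker, {\it The Hodge conjecture for cubic fourfolds}, Compositio Math. {\bf 34} (1977), 199--209.

\end{thebibliography}

\end{document}
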